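\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\scal}{\operatorname{scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Scalar curvature and average area in hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Scalar curvature, average area ratio, hyperbolic manifold, Dirac operator, Kato inequality, trace norm}
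\subjclass[2020]{Primary: 53C21; Secondary: 53C24, 53C27, 58J20}

\begin{abstract}
Gromov conjectured that a metric of scalar curvature at least $-6$ on a closed hyperbolic $3$-manifold cannot decrease the average area of the totally geodesic planes. Lowe and Neves proved this with the Ricci flow. We decide the corresponding question for $k$-planes in dimension $n$, for all $1\le k<n$. The sharp inequality holds for hypersurfaces, with rigidity, and it gives a sharp asymptotic lower bound for the least areas of closed hypersurfaces. In codimension at least two the average area can be arbitrarily small. In particular the conjecture for surfaces fails in every dimension $n\geq4$.
\end{abstract}

\maketitle

\section{Introduction}

The setting of this paper is scalar curvature comparison, with hyperbolic manifolds as models. We ask how small submanifolds can become when the hyperbolic metric is replaced by another metric with $\scal\geq-n(n-1)$.

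A first answer comes from the stability argument of R.~Schoen and S.-T.~Yau \cite{SY79}. In a $3$-manifold with $\scal\geq-6$, a closed two-sided stable minimal surface of genus $\gamma$ has area at least $\frac43\pi(\gamma-1)$. This is only one third of the area of a hyperbolic surface of that genus. In \cite{Gro91}, M.~Gromov proposed to consider all totally geodesic planes at once, by means of the following invariant.

\begin{definition}
Let $(M,g)$ and $(N,g_0)$ be closed connected oriented Riemannian $n$-manifolds, and let $1\le k\le n-1$. For a $k$-plane $\Pi$ tangent to $N$, let $\omega_\Pi$ be the volume form of $\Pi^\perp$, regarded as an $(n-k)$-covector. The \emph{average area ratio} of a smooth map $f:M\to N$ is
\[
\A_k(f)=\frac1{\vol N}\int_M\int_{\Pi\subset T_{f(x)}N}|f^*\omega_\Pi|\;d\Pi\;dv_g(x),
\]
where $d\Pi$ is the invariant probability measure on $k$-planes.
\end{definition}

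If $f$ is a local diffeomorphism, a change of variables gives Gromov's original expression: $\A_k(f)$ is the mean, over all pairs $(y,\Pi)$, of the sum over $x\in f^{-1}(y)$ of the factors by which $df_x^{-1}$ multiplies areas in $\Pi$. For a local isometry it equals $|\deg f|$.

For $N$ hyperbolic, $n=3$ and $\scal(g)\geq-6$, Gromov obtained the lower bound $\frac13|\deg f|$ for $\A_2(f)$. He conjectured that the factor $\frac13$ could be removed. B.~Lowe and A.~Neves \cite{LN21} proved this, in connection with the minimal surface entropy of \cite{CMN22}.

\begin{theorem}[Lowe--Neves]
Let $N$ be a closed hyperbolic $3$-manifold and let $f:(M,g)\to N$ be a local diffeomorphism. If $\scal(g)\geq-6$, then $\A_2(f)\geq|\deg f|$, with equality only for local isometries.
\end{theorem}

Their proof depends on the Ricci flow with surgery and on the Gauss--Bonnet formula. For $n\geq4$ the only result we know is local: R.~Jiang \cite{Jia22} proved the conjecture for $k=2$ and metrics near the hyperbolic one.

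In dimension three, surfaces are hypersurfaces, so the conjecture has more than one reading in higher dimensions. We show that the codimension decides whether it is true.

\begin{theo}\label{A}
Let $N$ be a closed oriented hyperbolic manifold of dimension $n\geq2$. Let $(M,g)$ be a closed connected oriented $n$-manifold with $\scal(g)\geq-n(n-1)$. Every smooth map $f:M\to N$ satisfies
\begin{equation}\label{main}
\A_{n-1}(f)\geq|\deg f|.
\end{equation}
If $\deg f\neq0$, equality holds if and only if $f$ is a local isometry.
\end{theo}

No spin assumption is made. The method also bounds the areas of minimizing hypersurfaces. Let $S\to N$ be a totally geodesic immersion of a closed connected oriented $(n-1)$-manifold. For a metric $g$ on $N$, let $\alpha_g(S)$ be the infimum of the $g$-areas of the smooth maps homotopic to this immersion. A sequence $S_i$ \emph{equidistributes} if the normalized area measures, lifted to the bundle of tangent hyperplanes of $N$, converge weakly to the invariant probability measure. For $n\geq3$ this is automatic when the images are pairwise distinct, by the work of Ratner and Mozes--Shah \cite{MS95}. Such sequences exist in the arithmetic manifolds defined by quadratic forms.

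\begin{theo}\label{B}
Let $(N,g_0)$ be a closed oriented hyperbolic $n$-manifold, and let $g$ be a metric on $N$ with $\scal(g)\geq-n(n-1)$. If $S_i$ equidistributes, then
\[
\liminf_{i\to\infty}\frac{\alpha_g(S_i)}{\area_{g_0}(S_i)}\geq1 .
\]
\end{theo}

In every higher codimension there is no positive lower bound at all.

\begin{theo}\label{C}
Let $(N,g_0)$ be a closed oriented hyperbolic $n$-manifold and let $1\le k\le n-2$. For every $\eps>0$ there is a metric $g$ on $N$ with $\scal(g)\geq-n(n-1)$ such that the identity map $(N,g)\to(N,g_0)$ has $\A_k<\eps$.
\end{theo}

The proof of Theorems \ref{A} and \ref{B} starts from the argument by which H.~Davaux \cite{Dav03}, after K.~Ono \cite{Ono88}, bounds the bottom of the spectrum of a universal covering. An index theorem produces a harmonic spinor. The Lichnerowicz formula and the Kato inequality then turn its length into a test function for a Rayleigh quotient. We apply this argument in a coordinate chart, to a Dirac operator with potential of the kind introduced by Callias and Witten \cite{Cal78,Wit82} and used in scalar curvature geometry in \cite{CZ24}. The main difficulty is that the resulting estimate concerns only the infinitesimal behaviour of a map. We overcome it by letting the ground states of the associated Schr\"odinger operators act as forces on the map.

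Several other ideas are borrowed. The Bochner formula for maps is that of Eells and Sampson \cite{ES64}; a Bochner formula for maps was used to study scalar curvature by Stern \cite{Ste22}. The proof of Theorem \ref{B} uses a barycenter construction in the spirit of Besson, Courtois and Gallot \cite{BCG95}. Theorem \ref{C} combines the deformation of Federer and Fleming \cite{FF60} with the drawstrings of Lee--Naber--Neumayer and Kazaras--Xu \cite{LNN23,KX25}. Kazaras, Song and Xu \cite{KSX23} used drawstrings to increase the volume entropy of hyperbolic $3$-manifolds, which is close to the case $n=3$, $k=1$ of Theorem \ref{C}.

\section{Outline of the proofs}

We first fix notation. The Laplacian is $\Delta=\operatorname{div}\operatorname{grad}$, and $\tau(f)$ is the tension field of $f$. Until Section \ref{SecAB}, $M$ and $N$ are closed connected Riemannian $n$-manifolds and $N$ has sectional curvature $\sec\le0$.

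For a linear map $P:T_xM\to T_yN$, choose orthonormal bases with $Pe_i=a_i\hat e_i$ and $a_i\geq0$. Put
\[
|P|_1=\sum_ia_i,\qquad \K(P)=-\sum_{i\neq j}\sec(\hat e_i,\hat e_j)\,a_ia_j .
\]
Both quantities are independent of the bases. The first is the \emph{trace norm}; it is a smooth function near invertible maps. Theorems \ref{A} and \ref{B} will follow from a deformation theorem.

\begin{theo}\label{D}
Let $\varphi:M\to N$ be smooth and let $\eta>0$. There is a Lipschitz map $f$ homotopic to $\varphi$ such that
\begin{equation}\label{tracebound}
\int_M|df|_1\le(1+\eta)\int_M|d\varphi|_1,
\end{equation}
and $\scal(x)+\K(df_x)\le4\eta$ at almost every point $x$ where $df_x$ is invertible.
\end{theo}

The proof uses a family of Schr\"odinger operators. Fix $\iota>0$ smaller than the injectivity radius of $N$. On the ball $B(y,\iota)\subset N$, let $\varrho_y$ be the distance to $y$, and put
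\[
Z_y=\operatorname{grad}\tfrac12\varrho_y^2,\qquad H_y=\Hess\tfrac12\varrho_y^2,\qquad Q_y=(2H_y-I)^{1/2}.
\]
Since $\sec\le0$, we have $H_y\geq I$ and $Q_y\geq I$. Let $B\subset M$ be a small geodesic ball and let $f$ be a Lipschitz map with $f(\overline B)\subset B(y,\iota)$. For a positive integer $t$, set
\[
W_{y,t}(f)=t^2\varrho_y(f)^2-t\,|Q_y(f)\,df|_1 .
\]
We write $\lambda_0(B,W)$ for the lowest Dirichlet eigenvalue of $-\Delta+W$ on $B$. There are three steps.
\begin{enumerate}
\item \textbf{We find a harmonic spinor} concentrated near a point $x_0$ at which $df$ is invertible.
\item \textbf{We deduce an approximate inequality.} For $y=f(x_0)$ and suitable large $t$,
\[
\lambda_0\big(B,W_{y,t}(f)\big)\le-\tfrac14\big(\scal(x_0)+\K(df_{x_0})\big)+o(1).
\]
\item \textbf{We construct a map} satisfying \eqref{tracebound} for which all these eigenvalues are at least $-\eta$.
\end{enumerate}

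Sections \ref{SecIndex}, \ref{SecApprox} and \ref{SecMap} carry out these steps. Theorems \ref{A} and \ref{B} are proved in Section \ref{SecAB}. Section \ref{SecC} proves Theorem \ref{C} and is independent of the others. Section \ref{SecRem} contains generalizations and remarks.

\section{Use of the index}\label{SecIndex}

Let $g$ be a metric on $\RR^n$ which is Euclidean outside a compact set. Choose an orthonormal frame $E_1,\dots,E_n$ which is standard outside a compact set. Let $F:\RR^n\to\RR^n$ be a Lipschitz map which agrees outside a compact set with $P=\operatorname{diag}(a_1,\dots,a_n)$, where all $a_i>0$.

On $\Lambda^*\RR^n\otimes\mathbb C$, graded by parity, consider the two anticommuting Clifford actions
\[
c(v)=v\wedge{}-\,i_v,\qquad \hat c(v)=v\wedge{}+\,i_v .
\]
The vector $E_i$ acts by $c_i=c(e_i)$. We use the spin connection built from $c$, which commutes with $\hat c$. Its Dirac operator $D$ satisfies $D^2=\nabla^*\nabla+\frac14\scal$. For $t>0$ put
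\[
D_t=D+t\,\hat c(F),\qquad\text{with domain}\quad \mathcal E=\{\psi\in H^1:\ |x|\psi\in L^2\}.
\]
We have $D\hat c(F)+\hat c(F)D=\sum_ic_i\,\hat c(dF(E_i))$. A singular value decomposition shows that this endomorphism has norm at most $|dF|_1$. Therefore
\begin{equation}\label{lich}
\|D_t\psi\|^2\geq\int|\nabla\psi|^2+\Big(\tfrac14\scal+t^2|F|^2-t|dF|_1\Big)|\psi|^2\qquad(\psi\in\mathcal E).
\end{equation}

\begin{proposition}\label{index}
For every $t>0$, the kernel of $D_t$ is not zero.
\end{proposition}

\begin{proof}
By \eqref{lich}, $\|\psi\|_{\mathcal E}\le C(\|D_t\psi\|+\|\psi\|)$. The inclusion $\mathcal E\subset L^2$ is compact, so $D_t:\mathcal E\to L^2$ has closed range and finite-dimensional kernel. The same holds along the linear homotopy from $(g,F)$ to the Euclidean metric and the map $P$. With continuously chosen frames, this homotopy gives a norm continuous path of semi-Fredholm operators. The index of the even part is thus constant along it.

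At the end of the path we have Witten's operator \cite{Wit82}, whose square is a sum of harmonic oscillators. Its kernel and cokernel are both spanned by the $0$-form $\exp(-\frac t2\sum a_ix_i^2)$. Hence the even part has index $1$.
\end{proof}

\section{Approximate inequality}\label{SecApprox}

\begin{lemma}[Key Lemma]\label{key}
Let $f:M\to N$ be Lipschitz. Suppose that $f$ is differentiable at $x_0$, that $x_0$ is a Lebesgue point of $df$, and that $P=df_{x_0}$ is invertible. Put $y=f(x_0)$. For every ball $B\ni x_0$ with $f(\overline B)\subset B(y,\iota)$,
\[
\liminf_{t\to\infty}\lambda_0\big(B,W_{y,t}(f)\big)\le-\tfrac14\big(\scal(x_0)+\K(P)\big).
\]
\end{lemma}

\begin{proof}
We proceed in three steps.

($a$) \emph{The test function.} Use normal coordinates at $x_0$ and $y$ in which $P=\operatorname{diag}(a_1,\dots,a_n)$. Then $F=\exp_y^{-1}\circ f$ satisfies $F(x)=Px+o(|x|)$ and $|F|=\varrho_y(f)$. With a cut-off function, interpolate between $F$ and $P$, and between $g$ and the Euclidean metric. We obtain data as in Section \ref{SecIndex} which agree with the original ones on a small ball $B'\subset B$ around $0$, and which satisfy $|F(x)|\geq c|x|$ on $\RR^n$.

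Let $\psi_t\in\ker D_t$ have norm $1$. Inequality \eqref{lich} gives $\int|x|^2|\psi_t|^2=O(1/t)$. Fix $\chi\in C_c^\infty(B',[0,1])$ equal to $1$ near $0$. Then $\|D_t(\chi\psi_t)\|^2=\int|d\chi|^2|\psi_t|^2=O(1/t)$. Put $u_t=\chi|\psi_t|$. Applying \eqref{lich} to $\chi\psi_t$, and then the Kato inequality, we get
\begin{equation}\label{kato}
\int|du_t|^2+\Big(\tfrac14\scal+t^2|F|^2-t|dF|_1\Big)u_t^2\le O(1/t).
\end{equation}
The measures $u_t^2\,dv_g$ converge to the Dirac mass at $x_0$. Hence
\begin{equation}\label{ray}
\int|du_t|^2+W_{y,t}(f)u_t^2\le-\tfrac14\scal(x_0)-\int G_tu_t^2+o(1),
\end{equation}
where $G_t=t\big(|Q_ydf|_1-|dF|_1\big)$. We have $G_t\geq0$, because $Q_y\geq I$ and $\exp_y^{-1}$ does not increase lengths.

($b$) \emph{The limit profile.} Put $\tilde u_t(\xi)=t^{-n/4}u_t(t^{-1/2}\xi)$. Dividing \eqref{kato} by $t$, we see that $\tilde u_t$ is bounded in $H^1$ and that $\int|\xi|^2\tilde u_t^2$ is bounded. Along a subsequence, $\tilde u_t$ converges weakly in $H^1$, strongly in $L^2$ and almost everywhere to some $u\geq0$ of norm $1$. Since $x_0$ is a Lebesgue point, we may also assume that $df(t^{-1/2}\xi)\to P$ for almost every $\xi$. In the limit,
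\[
\int_{\RR^n}|du|^2+\Big(|P\xi|^2-\sum a_i\Big)u^2\le0 .
\]
Thus $u$ is the ground state of the harmonic oscillator: $u^2$ is proportional to $\exp(-\sum a_i\xi_i^2)$. In particular $\int\xi_i\xi_j\,u^2=\delta_{ij}/2a_j$.

($c$) \emph{The curvature term.} For $z\in T_yN$ let $J_zv=-R(v,z)z$, with the sign for which $J_z\geq0$. Identify the tangent spaces of $N$ at $\exp_yz$ and at $y$ by parallel transport. The Jacobi equation gives
\[
H_y=I+\tfrac13J_z+O(|z|^3),\qquad d(\exp_y^{-1})=I-\tfrac16J_z+O(|z|^3),
\]
and so $Q_y=I+\frac13J_z+O(|z|^3)$. The derivative of $S\mapsto|(I+S)P|_1$ at $S=0$ is $\sum_ia_i\langle S\hat e_i,\hat e_i\rangle$. Therefore, for almost every $\xi$,
\[
G_t(t^{-1/2}\xi)\longrightarrow\frac12\sum_ia_i\langle J_{P\xi}\hat e_i,\hat e_i\rangle .
\]
By Fatou's lemma, along our subsequence,
\[
\liminf\int G_tu_t^2\geq-\frac12\sum_{i\neq j}a_i\sec(\hat e_i,\hat e_j)\frac{a_j^2}{2a_j}=\frac14\K(P).
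\]
We insert this in \eqref{ray} and use $u_t$ in the Rayleigh quotient.
\end{proof}

\section{Construction of the map}\label{SecMap}

Let $\mathcal B$ be a countable base of the topology of $M$ consisting of geodesic balls with smooth boundary. This section is devoted to the following statement.

\begin{proposition}\label{construction}
Let $\varphi:M\to N$ be smooth and let $\eta>0$. There is a Lipschitz map $f$ homotopic to $\varphi$ which satisfies \eqref{tracebound} and
\[
\lambda_0\big(B,W_{y,t}(f)\big)\geq-\eta
\]
for all $B\in\mathcal B$, $y\in N$ and integers $t\geq1$ such that $f(\overline B)\subset B(y,\iota/2)$.
\end{proposition}

Theorem \ref{D} follows at once from this proposition and Lemma \ref{key}, since almost every point is a point of differentiability of $f$ and a Lebesgue point of $df$.

\subsection{The coupled equation}
Choose $\kappa\geq0$ with $\Ric(g)\geq-\kappa g$, and $\delta>0$ with $(1+\eta)(1-\delta\kappa)\geq1$.

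We consider the maps $f=\exp_\varphi v$, where $v$ is a $C^1$ section of $\varphi^*TN$. Fix a lift $\tilde\varphi$ to the universal coverings; it determines a lift $\tilde f$ of each such map. For two of these maps put
\[
\varrho(f,f')=d(\tilde f,\tilde f'),\qquad Z(f,f')=-\exp_{\tilde f}^{-1}\tilde f' .
\]
These descend to a function on $M$ and a section of $f^*TN$. We use two standard consequences of $\sec\le0$. The first, from Rauch's theorem, is
\begin{equation}\label{rauch}
\nabla Z(f,f')=H\,df-L\,df',\qquad H=H^*\geq I,\quad\|L\|\le1 .
\end{equation}
The second, from the convexity of the squared distance on $\tilde N\times\tilde N$, is
\begin{equation}\label{convex}
\Delta\tfrac12\varrho(f,f')^2\geq\langle Z(f,f'),\tau(f)\rangle+\langle Z(f',f),\tau(f')\rangle .
\end{equation}

Enumerate the triples $(B_i,y_i,t_i)$, where $B_i\in\mathcal B$, $y_i$ lies in a countable dense subset of $N$, and $t_i$ is a positive integer. Let $\theta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,\iota/2]$ and to $0$ on $[3\iota/4,\infty)$. Put $\theta_i(f)=\theta(\max_{\overline B_i}d(f,y_i))$.

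When $\theta_i(f)>0$, let $\lambda_i(f)=\lambda_0(B_i,W_{y_i,t_i}(f))$, and let $u_i(f)$ be the positive ground state of $L^2$-norm $1$, extended by zero. Both depend continuously on $v\in C^1$. The potential is continuous, so $u_i\in W^{2,p}(B_i)$ for all $p<\infty$. As $u_i$ vanishes on $\partial B_i$, the function $u_i^2$ belongs to $W^{2,p}(M)$.

Fix an integer $l\geq1$ and define
\[
w_i(f)=l\,\theta_i(f)\,\big(-\lambda_i(f)-\eta\big)_+,\qquad m(f)=\sum_{i\le l}w_i\,t_i\,u_i^2\,Z_{y_i}(f),
\]
where the terms with $\theta_i=0$ are omitted. Thus an eigenvalue below $-\eta$ creates a force which pulls $f$ towards $y_i$.

For $s\in[0,1]$ let $\varphi_s=\exp_\varphi(-(1-s)\delta\tau(\varphi))$, so that $\varphi_1=\varphi$. We study the equation
\begin{equation}\label{eq}
\delta\,\tau(f)=Z(f,\varphi_s)+s\,m(f).
\end{equation}
In terms of $v$, we have $\tau(f)=(d\exp_\varphi)_v\big(\Delta v+q(x,v,\nabla v)\big)$ with $q$ smooth, and $(d\exp_\varphi)_v$ is invertible. Hence \eqref{eq} takes the form
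\begin{equation}\label{fixed}
v=(\Delta-1)^{-1}\mathcal G(s,v),
\end{equation}
where $\mathcal G:[0,1]\times C^1\to C^0$ is continuous and bounded on bounded sets. A solution lies in $W^{2,p}$ for all $p<\infty$. Since $m(f)$ is $C^1$, it then lies in $W^{3,p}$.

\subsection{Bochner formula for the trace norm}

\begin{lemma}\label{bochner}
Let $f$ solve \eqref{eq}, and put
\[
h=\delta|df|_1+\frac s2\sum_{i\le l}w_iu_i^2 .
\]
In the sense of distributions,
\begin{equation}\label{sub}
\Delta h\geq(1-\delta\kappa)|df|_1-|d\varphi_s|_1+s\sum_{i\le l}w_i(-\lambda_i)u_i^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $\eps>0$ let $\Phi_\eps(P)=\tr(P^*P+\eps^2)^{1/2}$. This function is smooth. It is convex, being the trace norm of the map $(P,\eps I)$. Let $U$ be its gradient at $df$. In a singular value decomposition of $df$,
\[
Ue_j=\frac{a_j}{(a_j^2+\eps^2)^{1/2}}\,\hat e_j,\qquad\text{so}\quad\|U\|\le1 .
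\]
By convexity and invariance under isometries, $\Delta\Phi_\eps(df)\geq\langle U,\Delta df\rangle$, where $\Delta df$ is the rough Laplacian. The Eells--Sampson formula reads
\[
(\Delta df)(X)=\nabla_X\tau(f)+df(\Ric X)-\sum_jR\big(df(X),df(e_j)\big)df(e_j).
\]
The last term pairs non-negatively with $U$, since $\sec\le0$. Hence, almost everywhere,
\begin{equation}\label{b1}
\Delta\Phi_\eps(df)\geq\langle U,\nabla\tau(f)\rangle-\kappa|df|_1 .
\end{equation}
We now estimate the terms of $\nabla\tau(f)$ given by \eqref{eq}.

Since $a^2(a^2+\eps^2)^{-1/2}\geq a-\eps$, formula \eqref{rauch} gives
\begin{equation}\label{b2}
\langle U,\nabla Z(f,\varphi_s)\rangle\geq|df|_1-n\eps-|d\varphi_s|_1 .
\end{equation}

Next fix $i$ with $w_i>0$, and drop the index. The identity $Q^2=2H-I$ implies
\[
|Q\,df|_1\le\sum_ja_j|Q\hat e_j|\le\sum_ja_j\frac{1+|Q\hat e_j|^2}2=\sum_ja_j\langle H\hat e_j,\hat e_j\rangle\le\langle U,H\,df\rangle+\eps\tr H .
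\]
Therefore, on $B$,
\begin{align*}
t\,\langle U,\nabla(u^2Z)\rangle&=tu^2\langle U,H\,df\rangle+2tu\,\langle U(\operatorname{grad}u),Z\rangle\\
&\geq t|Q\,df|_1u^2-|du|^2-t^2\varrho^2u^2-C\eps\\
&=-|du|^2-Wu^2-C\eps ,
\end{align*}
where $C$ does not depend on $\eps$. The eigenvalue equation gives $\frac12\Delta u^2=|du|^2+(W-\lambda)u^2$. Adding the two relations, we obtain
\begin{equation}\label{b3}
\tfrac12\Delta u^2+t\,\langle U,\nabla(u^2Z)\rangle\geq-\lambda u^2-C\eps .
\end{equation}
This also holds outside $B$, where $u=0$.

Multiply \eqref{b1} by $\delta$, substitute \eqref{eq}, and use \eqref{b2} and \eqref{b3}. This gives \eqref{sub} almost everywhere, with $\Phi_\eps(df)$ in place of $|df|_1$ in the definition of $h$ and with an error $O(\eps)$. The functions involved lie in $W^{2,p}$, so the inequality holds for distributions. Let $\eps\to0$.
\end{proof}

\begin{corollary*}
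\end{corollary*}

\begin{lemma}\label{apriori}
There is a constant $C$, independent of $l$ and $s$, such that every solution of \eqref{eq} satisfies $h\le C$. Moreover,
\begin{equation}\label{integral}
(1-\delta\kappa)\int_M|df|_1+s\sum_{i\le l}w_i|\lambda_i|\le\int_M|d\varphi_s|_1 .
\end{equation}
\end{lemma}

\begin{proof}
If $w_i>0$ then $\lambda_i<-\eta$. So integration of \eqref{sub} gives \eqref{integral}. This bounds $\int|df|_1$ and $s\eta\sum w_i$, and hence $\int h$. Inequality \eqref{sub} also gives $\Delta h\geq-\sup|d\varphi_s|_1$. The function $h$ is continuous. Green's formula on $M$, with a non-negative Green function, now bounds $\sup h$.
\end{proof}

\subsection{Existence}

\begin{lemma}\label{existence}
For every $l$, equation \eqref{eq} has a solution at $s=1$.
\end{lemma}

\begin{proof}
The right side of \eqref{fixed} is a compact map $[0,1]\times C^1\to C^1$, so we may use the Leray--Schauder degree.

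For fixed $l$, the solutions form a bounded set. Indeed, Lemma \ref{apriori} bounds $df$ and $s\,m(f)$. At a maximum point of $\varrho=\varrho(f,\varphi_s)$, formulas \eqref{convex} and \eqref{eq} give
\[
0\geq\varrho^2-\varrho\,|s\,m(f)|-\delta\varrho\,|\tau(\varphi_s)| .
\]
This bounds $v$. The bounds on $v$ and $df$ together bound $\nabla v$.

At $s=0$, the map $\varphi$ is a solution, because $Z(\varphi,\varphi_0)=\delta\tau(\varphi)$. If $f$ and $f'$ are two solutions, then \eqref{convex} gives
\[
\delta\Delta\tfrac12\varrho(f,f')^2\geq\langle Z(f,f'),Z(f,\varphi_0)\rangle+\langle Z(f',f),Z(f',\varphi_0)\rangle\geq\varrho(f,f')^2 .
\]
The second inequality holds because half the squared distance to a point of $\tilde N$ has Hessian at least $I$. By integration, $f=f'$. The linearization of the equation at $\varphi$ is
\[
v\longmapsto\delta\Big(\Delta v+\sum_jR\big(v,d\varphi(e_j)\big)d\varphi(e_j)\Big)-Hv,\qquad H\geq I .
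\]
It is negative definite, hence injective. So the degree at $s=0$ is $\pm1$, and there is a solution at $s=1$.
\end{proof}

\subsection{Proof of Proposition \ref{construction}}
Let $f_l$ be a solution at $s=1$. By Lemma \ref{apriori}, the maps $f_l$ are uniformly Lipschitz. A subsequence converges uniformly to a Lipschitz map $f$ homotopic to $\varphi$, and the differentials converge weakly in charts. The trace norm is convex, so its integral is lower semicontinuous. Thus \eqref{integral} implies \eqref{tracebound}.

Fix $i$ with $f(\overline B_i)\subset B(y_i,\iota/2)$. For large $l$ we have $\theta_i(f_l)=1$, and \eqref{integral} gives
\[
l\,\big(-\lambda_i(f_l)-\eta\big)_+^2\le\int_M|d\varphi|_1 .
\]
Hence $\liminf\lambda_i(f_l)\geq-\eta$. For $u\in H^1_0(B_i)$, convexity gives
\[
\int|Q_{y_i}(f)df|_1u^2\le\liminf\int|Q_{y_i}(f_l)df_l|_1u^2 .
\]
This term enters $W$ with a minus sign. Therefore
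\[
\int|du|^2+W_{y_i,t_i}(f)u^2\geq\limsup\int|du|^2+W_{y_i,t_i}(f_l)u^2\geq-\eta\int u^2 .
\]
Finally $W_{y,t}(f)$ depends continuously on $y$ in $L^\infty(B)$, so the inequality extends to every admissible $y$. This proves Proposition \ref{construction}, and with it Theorem \ref{D}. \qed

\section{Proof of Theorem \ref{A} and Theorem \ref{B}}\label{SecAB}

In this section $M$ and $N$ are oriented, $N$ is hyperbolic, and $\scal(g)\geq-n(n-1)$.

\begin{proposition}\label{trace}
Every smooth map $\varphi:M\to N$ satisfies
\[
\int_M|d\varphi|_1\geq n\,|\deg\varphi|\,\vol N .
\]
\end{proposition}

\begin{proof}
Let $f$ be given by Theorem \ref{D}, and put $J=|\det df|$. By the inequality of arithmetic and geometric means,
\begin{equation}\label{amgm}
\K(df)=\sum_{i\neq j}a_ia_j\geq n(n-1)J^{2/n}.
\end{equation}
Hence $J^{1/n}\le b$ almost everywhere, where $b^2=1+4\eta/n(n-1)$. It follows that $|df|_1\geq nJ^{1/n}\geq nb^{1-n}J$. So
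\[
(1+\eta)\int_M|d\varphi|_1\geq nb^{1-n}\int_MJ\geq nb^{1-n}|\deg\varphi|\,\vol N .
\]
Let $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
For the hyperplane $\Pi$ orthogonal to a unit vector $\nu=\sum\nu_i\hat e_i$,
\begin{equation}\label{jensen}
|f^*\omega_\Pi|=\Big(\sum a_i^2\nu_i^2\Big)^{1/2}\geq\sum a_i\nu_i^2 .
\end{equation}
The mean of the right side over $\nu$ is $|df|_1/n$. So \eqref{main} follows from Proposition \ref{trace}.

\subsection{Equality case}
Suppose that $\A_{n-1}(f)=|\deg f|\neq0$. Equality in \eqref{jensen} for all $\nu$ forces the singular values to coincide. Thus $f^*g_0=a^2g$ for a continuous function $a\geq0$, which is not identically zero.

Moreover, by Proposition \ref{trace}, $f$ minimizes $\int|df|_1$ in its homotopy class. On the open set $\{a>0\}$ the Euler--Lagrange equation is $\operatorname{div}(df/a)=0$. There $f$ is conformal, so $\tau(f)=(2-n)\,df(\operatorname{grad}\log a)$, and
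\[
0=\operatorname{div}(df/a)=(1-n)\,a^{-1}df(\operatorname{grad}\log a).
\]
Hence $a$ is locally constant on $\{a>0\}$. By continuity and connectedness, it is a positive constant. So $f$ is a covering and $\A_{n-1}(f)=a^{1-n}|\deg f|$, which gives $a=1$. The converse is clear. \qed

\subsection{Proof of Theorem \ref{B}}
Write $N=\Gamma\backslash\HH^n$. We turn a hypersurface of small $g$-area into a map of small trace norm. Fix $i$, and write $S=S_i=\Gamma_S\backslash P$, where $P$ is a hyperplane. The group $\Gamma_S\subset\Gamma$ preserves the signed distance $s$ to $P$. Put $c=\area_{g_0}(S)/\vol(N,g_0)$.

\smallskip
\noindent\textsf{From hypersurfaces to functions.}
A map homotopic to $S\to N$ lifts to a cycle homologous to $S$ in $\Gamma_S\backslash\HH^n\cong S\times\RR$. This cycle is the boundary of an integer valued function, equal to $1$ near the end $s\to-\infty$ and to $0$ near the other end. The total variation of this function is at most the area of the map. After truncation and smoothing, we obtain a smooth function $\chi$ with values in $[0,1]$, the same behaviour at the ends, and
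\begin{equation}\label{chi}
\int_{\Gamma_S\backslash\HH^n}|d\chi|_g\,dv_g\le\alpha_g(S)+\area_{g_0}(S)/i .
\end{equation}
For $\gamma\in\Gamma/\Gamma_S$ put $s_\gamma=s\circ\gamma^{-1}$ and $\chi_\gamma=\chi\circ\gamma^{-1}$.

\smallskip
\noindent\textsf{A convex potential.}
Fix a small $a>0$. Choose a smooth function $\beta$ on $\RR$ which vanishes on $(-\infty,-a]$, and whose second derivative is even, non-negative, supported in $(-a,a)$ and of integral $1$. Then $0\le\beta'\le1$ and $\beta(s)-\beta(-s)=s$. For $x,y\in\HH^n$ define
\[
b(x,y)=\sum_{\gamma\in\Gamma/\Gamma_S}\chi_\gamma(x)\,\beta(s_\gamma(y))+(1-\chi_\gamma(x))\,\beta(-s_\gamma(y)).
\]
The hyperplanes $\gamma P$ form a locally finite family. A term vanishes when $x$ and $y$ lie on the same side of $\gamma P$ and far from it. So the sum is locally finite, and $b$ is smooth and $\Gamma$-invariant.

Recall that $\Hess s=\tanh s\,(g_0-ds^2)$. The Hessian in $y$ of one term of $b$ is therefore non-negative if $|s_\gamma|\geq a$, and at least $\beta''(s_\gamma)\,ds_\gamma^2-a\,g_0$ otherwise.

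By unfolding, equidistribution says that the counting measure on the family $(\gamma P)$, divided by $c$, converges to the invariant measure on the space of hyperplanes. At any point $y$, this measure is $\cosh^{n-1}s\,ds\,d\nu$, where $s$ is the signed distance, $\nu$ is its gradient, and $d\nu$ is the probability measure on the unit sphere. By compactness of $N$, we have uniformly in $y$, as $i\to\infty$,
\[
\sum_\gamma\beta''(s_\gamma)\,ds_\gamma^2\geq c\Big(\frac1n-o(1)\Big)g_0,\qquad\#\{\gamma:|s_\gamma|<a\}\le3ac .
\]
So for large $i$,
\begin{equation}\label{hess}
\Hess_yb\geq c\Big(\frac1n-4a^2\Big)g_0>0 .
\end{equation}

\smallskip
\noindent\textsf{The barycenter map.}
Let $\varphi(x)$ be the unique minimum point of $b(x,\cdot)$. By the implicit function theorem, $\varphi$ is smooth. It is equivariant, so it descends to a map $(N,g)\to(N,g_0)$ homotopic to the identity. Differentiating the equation $\operatorname{grad}_yb(x,\varphi(x))=0$ gives
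\[
(\Hess_yb)\,d\varphi=-\sum_\gamma d\chi_\gamma\otimes\operatorname{grad}s_\gamma .
\]
By \eqref{hess}, $c(\frac1n-4a^2)|d\varphi|_1\le\sum_\gamma|d\chi_\gamma|_g$. We integrate over a fundamental domain of $\Gamma$, and apply Proposition \ref{trace} and \eqref{chi}:
\[
(1-4na^2)\area_{g_0}(S)\le\alpha_g(S)+\area_{g_0}(S)/i .
\]
Let $i\to\infty$, and then $a\to0$. \qed

\section{Proof of Theorem \ref{C}}\label{SecC}

We first push almost all the $k$-dimensional area into a submanifold of codimension two. We then shrink that submanifold. Norms and volumes refer to $g_0$ unless otherwise stated.

\subsection{Pushing into codimension two}
Let $\mathcal D$ be the set of smooth maps $N\to N$ which are $C^1$-limits of diffeomorphisms. It is closed under composition. For $G\in\mathcal D$ and a finite measure $\mu$ on $N$, put $G_\sharp\mu=G_*(\|dG\|^k\mu)$.

\begin{lemma}\label{push}
Let $S\subset N$ be a closed submanifold of dimension $p>k$, possibly disconnected. Suppose that $\mu|_S$ has bounded density with respect to the volume of $S$. For every $\eps>0$ there are $G\in\mathcal D$ and a closed submanifold $S'$ of dimension $p-1$ such that $(G_\sharp\mu)|_{S'}$ has bounded density and
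\[
(G_\sharp\mu)(N\setminus S')\le\mu(N\setminus S)+\eps .
\]
\end{lemma}

\begin{proof}
For small $r>0$, choose a smooth function $\sigma$ on $[0,1]$ with the following properties. It is linear near $0$ with $\sigma(0)=0$, equal to $1-r$ on $[r,1-r]$, and equal to the identity near $1$. Outside $[r,1-r]$ its derivative is positive. Finally $\sigma'\le2/r$ everywhere, and $\sigma'\le3$ on $[1-r,1]$.

The map $\vartheta(x)=\sigma(|x|)\,x/|x|$ of the unit ball of $\RR^n$ has $\|d\vartheta\|\le2/r$ everywhere and $\|d\vartheta\|\le3$ for $|x|\geq1-r$. It is the $C^1$-limit of the diffeomorphisms $(1-e)\vartheta+e\operatorname{id}$ as $e\downarrow0$.

By Vitali's theorem, there are finitely many disjoint closed coordinate balls $E_j\subset N$ of diameter less than $\eps'$ which cover $S$ up to $p$-volume $\eps'$. We choose them so that $S\cap E_j$ corresponds to $\RR^p$, and so that the coordinates are $2$-bi-Lipschitz up to a scale factor. Let $G$ be $\vartheta$ in each $E_j$ and the identity elsewhere. Let $S'$ be the union of the spheres $\{x\in\RR^p:|x|=1-r\}$.

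The set $G^{-1}(S')$ is the union of the annuli $\{x\in\RR^p:r\le|x|\le1-r\}$, on which $G$ is radial projection. So the density on $S'$ is bounded. The rest of $S$ consists of the inner balls, the outer shells and the uncovered part. Together they contribute at most $C(r^{p-k}+r+\eps')$ to $G_\sharp\mu$, with $C$ independent of $r$ and $\eps'$. The set $N\setminus S$ contributes at most
\[
\mu(N\setminus S)+Cr^{-k}\,\mu\{0<d(\cdot,S)<\eps'\}.
\]
Choose first $r$, and then $\eps'$, small enough.
\end{proof}

\subsection{Drawstrings}
The next lemma is a version of the construction in \cite{LNN23,KX25}. We include a proof of the form that we need.

\begin{lemma}\label{draw}
Let $\Sigma\subset N$ be a closed submanifold of codimension two, and let $L>0$. There are metrics $g_\eps$, defined for small $\eps>0$, and a constant $C$ such that
\[
\scal(g_\eps)\geq\scal(g_0)-C\eps,\qquad g_\eps\le Cg_0,\qquad g_\eps=e^{-2L}g_0\ \text{ on }T\Sigma .
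\]
As $\eps\to0$, $g_\eps\to g_0$ at every point of $N\setminus\Sigma$.
\end{lemma}

\begin{proof}
Let $r$ be the distance to $\Sigma$. In a thin tubular neighbourhood, let $\mathcal N$ be the field of planes tangent to the normal geodesic discs, and let $\mathcal T=\mathcal N^\perp$. For a function $u$ with values in $[0,L]$, put
\[
g_u=e^{-2u}g_0|_{\mathcal T}+e^{2(n-1)u}g_0|_{\mathcal N}.
\]
The second order part of the scalar curvature is $g^{ik}g^{jl}(\partial_i\partial_jg_{kl}-\partial_i\partial_kg_{jl})$. Since $-(n-2)+2(n-1)=n$, we find
\begin{multline*}
\scal(g_u)=\scal(g_0)-2e^{-2(n-1)u}\tr_{\mathcal N}\Hess u-2(n+1)e^{2u}\tr_{\mathcal T}\Hess u\\
+O(u+|du|+|du|^2),
\end{multline*}
with constants depending only on $g_0$, $\Sigma$ and $L$. If $u=u(r)$, then
\[
\tr_{\mathcal N}\Hess u=u''+u'/r+O(|u'|),\qquad\tr_{\mathcal T}\Hess u=O(|u'|).
\]

Put $b=\exp(-e^{L/\eps})$, $\rho=(r^2+b^2)^{1/2}$, $T=-\log\rho$ and $q=1/(\rho T)$. We work in a neighbourhood where $T\geq1$. There the function $\ell=\log T$ satisfies $0\le\ell\le q$, $|\ell'|\le q$ and
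\[
\ell''+\frac{\ell'}r=-\frac{2b^2}{\rho^4T}-\frac{r^2}{\rho^4T^2}\le-q^2 .
\]
Let $\chi(r)\in[0,1]$ be a fixed cut-off function, supported in this neighbourhood and equal to $1$ near $r=0$. Take $u=\eps\chi\ell$, and call the resulting metric $g_\eps$. Then $0\le u\le L$, $u=L$ on $\Sigma$, and $u\to0$ off $\Sigma$.

Where $\chi$ is identically $1$,
\[
\scal(g_\eps)-\scal(g_0)\geq\eps\big(2e^{-2(n-1)L}q^2-Cq-C\eps q^2\big)\geq-C'\eps
\]
for small $\eps$. Elsewhere $u=O(\eps)$ in $C^2$. The lemma follows.
\end{proof}

\subsection{End of the proof}
For $G\in\mathcal D$ and a metric $g$, let $I(G,g)$ be the integral, with respect to $dv_{g_0}$, of the operator norm of $\Lambda^kdG$ from $g_0$ to $g$.

Apply Lemma \ref{push} to the volume measure with $S=N$. Since $n-1>k$, we can apply it again to the resulting measure and hypersurface. By composition we get $G\in\mathcal D$ and a closed submanifold $\Sigma$ of codimension two with
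\[
\int_{G^{-1}(N\setminus\Sigma)}\|\Lambda^kdG\|\le2\eps .
\]
At almost every point of $G^{-1}(\Sigma)$, the image of $dG$ is tangent to $\Sigma$. For the metrics $g_{\eps'}$ of Lemma \ref{draw}, dominated convergence gives
\[
\limsup_{\eps'\to0}I(G,g_{\eps'})\le2\eps+e^{-kL}I(G,g_0).
\]
Choose $L$ large and then $\eps'$ small. Multiply $g_{\eps'}$ by a constant slightly larger than $1$, and approximate $G$ in $C^1$ by a diffeomorphism $G'$. We obtain a metric $g'$ with $\scal(g')\geq-n(n-1)$ and $I(G',g')<3\eps$.

For $g=G'^*g'$, the identity map $(N,g)\to(N,g_0)$ has $\A_k\le I(G',g')/\vol(N,g_0)$. As $\eps$ is arbitrary, Theorem \ref{C} is proved. \qed

\section{Generalizations and remarks}\label{SecRem}

\subsection{Other targets}
In the proof of \eqref{main}, constant curvature was used only in \eqref{amgm}. This gives the following extension, which covers all compact locally symmetric spaces of non-compact type with their Einstein metrics.

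\begin{theo}
Theorem \ref{A} remains true if $N$ has $\sec\le-1$, or if $N$ has $\sec\le0$ and $\Ric=-(n-1)g_0$.
\end{theo}

\begin{proof}
If $\sec\le-1$, the inequality $\K(df)\geq n(n-1)J^{2/n}$ is immediate. In the Einstein case, the numbers $-\sec(\hat e_i,\hat e_j)/n(n-1)$ for $i\neq j$ are non-negative and have sum $1$. In the geometric mean of the products $a_ia_j$ with these weights, each $a_i$ has exponent $2/n$. So the inequality holds again. The rest of the proof is unchanged.
\end{proof}

\subsection{On the Kato inequality and the spin condition}
The optimal constant in \cite{Dav03} comes from the refined Kato inequality. In Lemma \ref{key} the classical inequality is already sharp, because the limit spinor is a Gaussian multiple of a constant spinor.

Spinors are used only inside one chart, which is why $M$ need not be spin. For instance, when $N$ is a flat torus, Theorem \ref{D} recovers the theorem of Schoen--Yau and Gromov--Lawson \cite{SY22,GL80} that a manifold with a map of non-zero degree to the torus has no metric of positive scalar curvature.

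\subsection{On least areas}
Theorem \ref{B} has no analogue in higher codimension. If closed totally geodesic $k$-dimensional submanifolds equidistribute, the ratios of their $g$-areas to their $g_0$-areas converge to $\A_k(\operatorname{id})$, which can be arbitrarily small by Theorem \ref{C}. We have not determined whether equality in Theorem \ref{B} forces $g$ to be hyperbolic.

\end{document}
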